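\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[left=2cm,right=2cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{counterexample}[theorem]{Counterexample}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Amin}{A_{\mathrm{min}}}
\newcommand{\call}{\mathrm{c}_{\mathrm{all}}}
\newcommand{\pr}{\operatorname{pr}}
\begin{document}
\title{Extremal Lagrangian submanifolds of the symplectic ball}
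\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cieliebak and Mohnke conjectured, and Faisal proved, that a Lagrangian torus of largest symplectic area in a closed ball lies on the boundary sphere. We prove this rigidity for Lagrangians of arbitrary topology. For $n\geq 2$, a closed Lagrangian submanifold of the ball $\bar B^{2n}(1)$ that is not contained in the boundary bounds a holomorphic disk of area less than $1/2$. Hence the maximizers of the symplectic area among all closed Lagrangians lie on the boundary. We show that they are exactly the Hopf preimages of the monotone Lagrangians of minimal Maslov number $n$ in $\CP^{n-1}$, so they are homotopy equivalent to $(S^1\times S^{n-1})/\Z_2$. The same method strengthens the theorem for tori. Counterexamples show that the rigidity can fail if one maximizes within a fixed diffeomorphism type, or if one replaces the ball by an ellipsoid or a polydisk.
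\end{abstract}

\tableofcontents
\parskip=4pt

\section{Introduction and statements of results}
\subsection{Introduction}
We equip $\C^n$ with the symplectic form $\omega=d\lambda$, where $\lambda=\frac12\sum_j(x_jdy_j-y_jdx_j)$, and write
\[\bar B^{2n}(a):=\{z\in\C^n:\pi|z|^2\leq a\}.\]
Throughout, $n\geq2$. Unless stated otherwise, Lagrangian submanifolds are closed, connected and embedded. They need not be orientable.

\begin{definition}[Cieliebak--Mohnke \cite{CM}]
The symplectic area of a Lagrangian $L\subset(X,\omega)$ is
\[\Amin(L):=\inf\{\omega(A):A\in\pi_2(X,L),\ \omega(A)>0\}.\]
The supremum of $\Amin$ over the Lagrangian tori in $X$ is the Lagrangian capacity $\mathrm{c}_L(X)$. A torus that attains it is called extremal.
\end{definition}

Cieliebak and Mohnke showed that $\mathrm{c}_L(\bar B^{2n}(1))=1/n$ and conjectured the following statement \cite[Corollary 1.3, Conjecture 1.9]{CM}.

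\begin{theorem}[Faisal {\cite[Theorem 1.7]{Fa}}]\label{faisal}
Extremal Lagrangian tori in $\bar B^{2n}(1)$ are contained in $\partial\bar B^{2n}(1)$.
\end{theorem}

The case $n=2$ is due to Dimitroglou Rizell \cite{DR}. Faisal also treated the domains $\bar B^{2k}(1)\times\C^{n-k}$ and four-dimensional ellipsoids. The strongest extension we know of is due to Faisal and Li \cite{FL}. It covers oriented aspherical spin Lagrangians in a class of Liouville domains that includes all ellipsoids. All these proofs depend on the asphericity of the Lagrangian.

In \cite[Remark 1.6]{CM}, Cieliebak and Mohnke consider the capacity defined with no restriction on the topology.

\begin{definition}
Let $\call(X)$ be the supremum of $\Amin$ over all Lagrangian submanifolds of $X$. We call $L\subset X$ \emph{globally extremal} if $\Amin(L)=\call(X)$.
\end{definition}

For $n\geq3$, tori are not globally extremal in the ball. Indeed, the Lagrangian
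\[L_0:=\{e^{i\theta}x:\theta\in\R,\ x\in\R^n,\ \pi|x|^2=1\}\cong(S^1\times S^{n-1})/\Z_2\]
has $\lambda|_{L_0}=d\theta/2\pi$, and so $\Amin(L_0)=1/2$. The equality $\call(\bar B^{2n}(1))=1/2$ is recorded as a conjecture in \cite{FL}. Our subject is the location and the shape of the Lagrangians that attain this value.

\subsection{Statements of results}
For a Lagrangian $L\subset\C^n$, let $\hbar(L)>0$ be the infimum of the areas of the non-constant holomorphic disks with boundary on $L$. The complex structure is always the standard one. Note that $\hbar(L)\geq\Amin(L)$.

\begin{theorem}\label{main}
Let $L\subset\bar B^{2n}(1)$ be any Lagrangian submanifold. If $L$ is not contained in $\partial\bar B^{2n}(1)$, then $\hbar(L)<1/2$.
\end{theorem}

\begin{corollary}\label{boundary}
We have $\call(\bar B^{2n}(1))=1/2$, and every globally extremal Lagrangian submanifold of $\bar B^{2n}(1)$ is contained in the boundary.
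\end{corollary}
\begin{proof}[Proof of Corollary \ref{boundary}]
If $\Amin(L)>1/2$, then a slightly shrunk copy of $L$ contradicts Theorem \ref{main}. Together with the example $L_0$, this gives the capacity. The second assertion follows from $\hbar(L)\geq\Amin(L)$.
\end{proof}

There are infinitely many Hamiltonian isotopy classes of extremal tori for $n\geq3$, by \cite[Corollary 1.10]{Fa}. Globally extremal Lagrangians are more constrained. Let $P:\partial\bar B^{2n}(1)\to\CP^{n-1}$ be the Hopf map, and give $\CP^{n-1}$ the reduced symplectic form, for which lines have area $1$.

\begin{theorem}\label{classification}
A Lagrangian $L\subset\bar B^{2n}(1)$ is globally extremal if and only if $L=P^{-1}(\bar L)$ for a monotone Lagrangian $\bar L\subset\CP^{n-1}$ of minimal Maslov number $n$. In that case $L$ is monotone of minimal Maslov number $n$ and homotopy equivalent to $L_0$.
\end{theorem}

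The assertion about the homotopy type uses a theorem of Konstantinov and Smith \cite{KS}.

\begin{corollary}\label{unique}
For $n\in\{2,3\}$, every globally extremal Lagrangian in $\bar B^{2n}(1)$ is carried to $L_0$ by a Hamiltonian isotopy that preserves the boundary sphere.
\end{corollary}
\begin{proof}[Proof of Corollary \ref{unique}]
By Theorem \ref{classification} and \cite{KS}, $\bar L$ is either an area-bisecting circle in $\CP^1$ or a Lagrangian $\RP^2$ in $\CP^2$. In both cases it is Hamiltonian isotopic to the standard $\RP^{n-1}$; for $\RP^2$ see \cite{LW}. Pull the Hamiltonian back by $P$, extend it homogeneously, and cut it off near the origin.
\end{proof}

A topological hypothesis lowers the constant in Theorem \ref{main}.

\begin{theorem}\label{tori}
Let $1\leq k\leq n$ and let $L\subset\bar B^{2k}(1)\times\C^{n-k}$ be a Lagrangian. Suppose that some connected finite cover of $L$ is oriented and spin and has a map of non-zero degree to $T^n$. If $L$ is not contained in $\partial\bar B^{2k}(1)\times\C^{n-k}$, then $\hbar(L)<1/k$.
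\end{theorem}

This contains Theorem \ref{faisal} and \cite[Theorem 1.8]{Fa}. It replaces $\Amin$ by the larger number $\hbar$, and $L$ need not be aspherical. It does not contain the results of \cite{FL} for other domains or for other aspherical manifolds.

Theorem \ref{faisal} and Corollary \ref{boundary} suggest a common generalization: for every closed manifold $Q$, an embedding that maximizes $\Amin$ among the Lagrangian embeddings of $Q$ into the ball should lie on the boundary. This is false.

\begin{theorem}\label{surface}
There is a non-orientable Lagrangian surface $\Sigma\subset\bar B^4(1)$ with $\chi(\Sigma)=-4$ and $\Amin(\Sigma)=1/5$ which meets the boundary in exactly two Hopf circles. It maximizes $\Amin$ among all Lagrangian surfaces of negative Euler characteristic in $\bar B^4(1)$.
\end{theorem}

The ball also matters. In contrast with the results for tori in \cite{Fa,FL}, Corollary \ref{boundary} does not extend to all ellipsoids or polydisks.

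\begin{counterexample}
Let $n\geq4$ and $a>1$. The ellipsoid
\[E=\{\pi|z_1|^2+\dots+\pi|z_{n-1}|^2+\pi|z_n|^2/a\leq1\}\]
lies in $\bar B^{2n-2}(1)\times\C$, so $\call(E)\leq1/2$ by Corollary \ref{cylinder} below. Hence $L_0$ is globally extremal in $E$, although it meets the interior.

The polydisk $\bar B^2(1)^4$ has displacement energy at most $1$, so $\call\leq1$ by \cite{Ch}. It contains the Lagrangian $\{(e^{i\theta}z,\bar z):z\in\C^2,\ \pi|z|^2=1\}\cong S^1\times S^3$, on which $\lambda=d\theta/2\pi$. This Lagrangian is globally extremal and meets the interior.\qed
\end{counterexample}

The proofs of the rigidity results use Gromov's equation $\partial_{\bar z}u=v$ for disks with boundary on $L$ \cite{Gr}. We let the constant vector $v$ vary and keep track of the rotations of the disk. Rotational symmetry has been used to study Lagrangian embeddings by Viterbo \cite{Vi}, and by Faisal and Li \cite{FL} within Fukaya's string topology approach \cite{Fu}. We use it through a Borsuk--Ulam argument in the style of Fadell and Rabinowitz \cite{FR}, which forces several bubbles to form at once. In the extremal case the bubbles absorb all the energy, and what remains is a Hopf circle on $L$. A dimension count shows that these circles fill an open subset of $L$, and a local argument shows that they then fill all of $L$. The bubbles never have to be made transverse or glued.

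Section \ref{framework} sets up the moduli space, and Section \ref{BU} proves the Borsuk--Ulam statement. Theorems \ref{main}, \ref{classification}, \ref{tori} and \ref{surface} are proved in Sections \ref{pfmain}, \ref{pfclass}, \ref{pftori} and \ref{pfsurface}, respectively.

\section{Holomorphic disk framework}\label{framework}
In this section and the next, $1\leq k\leq n$ and $L\subset\bar B^{2k}(1)\times\C^{n-k}$ is a Lagrangian. We identify $\C^k$ with $\C^k\times\{0\}$. Let $\pr:\C^n\to\C^k$ be the projection and put $H(z):=\pi|\pr z|^2$. Thus $H\leq1$ on $L$.

\subsection{Closed characteristics on the Lagrangian}
The function $H$ generates the circle action $\sigma_s$, $s\in\R/\Z$, that multiplies the first $k$ coordinates by $e^{2\pi is}$. Define the compact set
\[K:=\{x\in L: H(x)=1\text{ and }\sigma_s(x)\in L\text{ for all }s\}.\]
The next lemma is in the spirit of \cite[Appendix B]{CM}.

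\begin{lemma}\label{continuation}
If $K$ has non-empty interior in $L$, then $K=L$.
\end{lemma}
\begin{proof}
Let $K'$ be the set of $x\in K$ such that $d\sigma_s(T_xL)=T_{\sigma_s(x)}L$ for all $s$. It is closed. If $U\subset K$ is open in $L$, then each $\sigma_s(U)$ is an $n$-dimensional submanifold of $L$. Hence $\operatorname{int}K\subset K'$. We show that $K'\subset\operatorname{int}K$. Then $\operatorname{int}K$ is open and closed in the connected manifold $L$, and the lemma follows.

Let $x\in K'$. After a unitary transformation of $\C^k$ and a translation of $\C^{n-k}$, we have $x=(\pi^{-1/2},0,\dots,0)$. Near the orbit of $x$ we use the coordinates
\[s=\frac{\arg z_1}{2\pi},\qquad H,\qquad \zeta=(e^{-2\pi is}z_2,\dots,e^{-2\pi is}z_k,z_{k+1},\dots,z_n).\]
In these coordinates $\omega=dH\wedge ds+\omega_{\C^{n-1}}$, and the action is translation in $s$. The Lagrangian subspace $T_xL$ contains $\partial_s$, so it equals $\R\partial_s\oplus V$ for a Lagrangian subspace $V\subset\C^{n-1}$. Choose linear coordinates $(y,\eta)$ on $\C^{n-1}$ with $\omega_{\C^{n-1}}=d\eta\wedge dy$ and $V=\{\eta=0\}$.

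Since $x\in K'$, the tangent space of $L$ is spanned by $\partial_s$ and the $\partial_{y_j}$ along the whole orbit. So near the orbit $L$ is a graph
\[H=1+a(s,y),\quad\eta=b(s,y),\qquad(s,y)\in\R/\Z\times\{|y|<\epsilon\},\]
and the form $a\,ds+b\,dy$ is closed. Its period $\int_0^1a(s,y)\,ds$ is independent of $y$ and vanishes at $y=0$. Since $a\leq0$, we get $a\equiv0$. Closedness then gives $\partial_sb=0$. Thus the graph is a union of orbits in $\{H=1\}$, and $x\in\operatorname{int}K$.
\end{proof}

\subsection{The moduli space}
Let $D\subset\C$ be the closed unit disk, and fix a connected finite covering $q:\hat L\to L$. Let $\cB$ be the space of maps $u\in W^{3,2}(D,\C^n)$ equipped with a contractible loop $\hat u:\partial D\to\hat L$ such that $q\circ\hat u=u|_{\partial D}$. It is a connected Hilbert manifold, and it contains $\hat L$ as the set of constant maps. Define
\[\cM:=\{u\in\cB:\partial_{\bar z}u\text{ is a constant vector }v\in\C^k\}.\]
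An element of $\cM$ has the form $u=v\bar z+h$ with $h$ holomorphic. On the annulus $\frac12\leq|z|\leq1$, the map $v/z+h$ is holomorphic and has the same boundary values as $u$ on $\partial D$. So $u$ is smooth, by boundary regularity. It is also harmonic, and hence bounded by $\max_{x\in L}|x|$. We associate to $u$ the measure $\nu_u:=|h'|^2dx\,dy$ on $D$.

\begin{lemma}\label{energy}
For every $u=v\bar z+h\in\cM$ we have
\[\nu_u(D)=\pi|v|^2\qquad\text{and}\qquad\pi|v|^2+\frac1{2\pi}\int_0^{2\pi}H(h(e^{i\theta}))\,d\theta\leq1.\]
\end{lemma}
\begin{proof}
We have $u^*\omega=(|h'|^2-|v|^2)\,dx\,dy$. Its integral vanishes because the boundary loop is contractible in $L$. By Parseval's identity, the left side of the inequality is the mean of $H\circ u$ over $\partial D$.
\end{proof}

The next lemma is a simple case of the reverse isoperimetric inequality of Groman--Solomon \cite{GS} and Duval \cite{Du}.

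\begin{lemma}\label{length}
The loops $u|_{\partial D}$, $u\in\cM$, have uniformly bounded length.
\end{lemma}
\begin{proof}
Choose a compactly supported smooth map $\mathbf n:\C^n\to\C^n$ which, near $L$, sends a point to its displacement from the nearest point of $L$. It vanishes on $L$, and its differential at $x\in L$ is the orthogonal projection onto $iT_xL$. Put $b=\mathbf n\circ u$. Since $u$ is harmonic, $|\Delta b|\leq A|\nabla u|^2$ for a constant $A$ depending only on $\mathbf n$.

As $b$ vanishes on $\partial D$, Green's formula expresses $\partial_rb(e^{i\theta})$ as the integral of $\Delta b$ against the Poisson kernel. This kernel is positive and has integral $1$ in $\theta$. Therefore
\[\int_0^{2\pi}|\partial_rb|\,d\theta\leq\int_D|\Delta b|\leq A\int_D|\nabla u|^2=4A\pi|v|^2\leq4A.\]
On $\partial D$ we have $\partial_ru=-i\partial_\theta u+2v\bar z$, and $\partial_\theta u$ is tangent to $L$. Hence $|\partial_\theta u|\leq|\partial_rb|+2|v|$.
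\end{proof}

\subsection{Compactness}
\begin{lemma}\label{compact}
Every sequence in $\cM$ has a subsequence $u_j$ for which there are a finite set $S\subset\partial D$ and a map $u_\infty=v\bar z+h$, with $h$ holomorphic, such that the following hold.
\begin{enumerate}
\item[(1)] We have $u_j\to u_\infty$ in $C^\infty_{\mathrm{loc}}(D\setminus S)$. If $S=\emptyset$, then $u_j$ converges in $\cB$.
\item[(2)] The measures $\nu_{u_j}$ converge weakly to
\[\nu=|h'|^2dx\,dy+\sum_{\zeta\in S}a_\zeta\delta_\zeta,\qquad\text{where }a_\zeta\geq\hbar(L)\text{ and }\nu(D)=\pi|v|^2\leq1.\]
\item[(3)] If $\nu$ is purely atomic of mass $1$, then $u_\infty=v\bar z+w$ with $w\in\{0\}\times\C^{n-k}$ and $v+w\in K$.
\item[(4)] If $k=n$ and $\nu(D)=1$, then $\nu$ is purely atomic.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $u_j=v_j\bar z+h_j$. After passing to a subsequence, the vectors $v_j$ and the measures $\nu_{u_j}$ converge, and the uniformly bounded functions $h_j$ converge locally uniformly in the open disk.

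The holomorphic maps $v_j/z+h_j$ on $\frac12\leq|z|\leq1$ have bounded image and bounded energy, and they send $\partial D$ to $L$. We apply convergence modulo bubbling \cite[Theorem 4.6.1]{MS}. A subsequence converges smoothly away from finitely many points of $\partial D$. At each of these points, the energy that concentrates is at least the area of a non-constant holomorphic disk on $L$, since $\C^n$ contains no non-constant holomorphic spheres. The derivatives of $v_j/z$ are uniformly bounded on the annulus, so the same masses concentrate for $\nu_{u_j}$. The lifts $\hat u_j$ converge on each component of $\partial D\setminus S$ along a further subsequence. This proves (1) and (2).

If $\nu(D)=1$, then $\pr h_j\to0$ in $L^2(\partial D)$ by Lemma \ref{energy}, so $\pr h=0$. This gives (4). If in addition $\nu$ is purely atomic, then $h$ is a constant $w$. The circle $u_\infty(\partial D)$ lies in the closed set $L$ and is the orbit of $v+w$. This gives (3).
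\end{proof}

\section{A Borsuk--Ulam theorem for bubbling configurations}\label{BU}
\subsection{Cohomology and dimension}
We use sheaf (equivalently, \v Cech) cohomology of metrizable spaces \cite{Br}. A class that vanishes on a closed subset vanishes on a neighborhood of that subset. Also, if two classes vanish on two open sets covering the space, one on each, then their product is zero. These facts give:
\begin{itemize}
\item[(P)] If $Y_0\subset Y$ is closed, $\alpha|_{Y\setminus Y_0}=0$ and $\alpha\beta\neq0$, then $\beta|_{Y_0}\neq0$.
\end{itemize}
We write $\dim$ for the covering dimension, with $\dim\emptyset=-1$. The following facts about compact metrizable spaces are classical \cite{HW,Br}.
\begin{itemize}
\item[(D1)] Cohomology with coefficients in any sheaf vanishes in degrees above the dimension.
\item[(D2)] If a continuous map $Y\to Y'$ has countable fibers, then $\dim Y\leq\dim Y'$.
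\item[(D3)] The dimension of a finite union of closed subsets is the maximum of their dimensions, and $\dim(Y\times Y')\leq\dim Y+\dim Y'$. In particular, dividing by a free action of a finite group does not change the dimension.
\item[(D4)] A compact subset of an $m$-manifold has dimension $m$ if and only if it has an interior point.
\end{itemize}

\subsection{The space of limits}
\begin{definition}
A \emph{test datum} for $L$ consists of a prime $p$, a connected finite covering $q:\hat L\to L$, a closed connected submanifold $C\subset\hat L$ of dimension $d\geq1$, and a smooth map $f:\hat L\to T^d=\R^d/\Z^d$, subject to the following conditions.
\begin{itemize}
\item If $p$ is odd, then $\hat L$ is oriented and spin, and $C=\hat L$.
\item The degree of $f|_C$ is non-zero in $\F_p$.
\item The integer $r:=2k-1-n+d$ is non-negative.
\end{itemize}
\end{definition}

Fix a test datum. Unless stated otherwise, coefficients are in $\F_p$. The group $G$ of $p$-th roots of unity acts smoothly on $\cB$ by $(g\cdot u)(z)=u(g^{-1}z)$. This action preserves $\cM$, sends $v$ to $gv$, and rotates $\nu_u$ by $g$. It also preserves
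\[\cM^C:=\{u\in\cM:\hat u(1)\in C\text{ and }\hat u(-1)\in C\},\]
which is all of $\cM$ when $p$ is odd. We use two $G$-invariant maps on $\cB$.
\begin{itemize}
\item The function $\rho(u):=\sum_{j=0}^3\int_D|\nabla^ju|^2$ is smooth. It is proper on $\cM$, by Lemma \ref{compact} and the inclusion $W^{3,2}\subset C^1$.
\item Since $\hat u$ is contractible, $f\circ\hat u$ lifts to a loop in $\R^d$. Let $c(u)\in T^d$ be the mean value of this lift modulo $\Z^d$. The map $c$ is continuous and agrees with $f$ on the constant maps.
\end{itemize}
Let $\mathcal P$ be the compact metrizable space of positive measures of mass at most $1$ on $D$, with the weak topology. The map
\[\Theta:\cM\to\C^k\times\C^n\times\mathcal P\times T^d,\qquad\Theta(u):=(v,u(0),\nu_u,c(u)),\]
is continuous and equivariant, where $G$ acts trivially on $\C^n$ and $T^d$. Its image is relatively compact. Define
\[\cX:=\Big\{\lim_{j\to\infty}\Theta(u_j):u_j\in\cM^C,\ \rho(u_j)\to\infty\Big\}.\]
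This is a compact $G$-invariant set. By Lemma \ref{compact}, at each point $(v,w,\nu,c)\in\cX$ the measure $\nu$ has at least one atom, and all its atoms lie on $\partial D$ and have mass at least $\hbar(L)$. In particular $v\neq0$, so $G$ acts freely on $\cX$.

Let $\cX_1\subset\cX$ be the set where $\nu$ is purely atomic of mass $1$. It is closed, because the number of atoms is bounded.

\begin{lemma}\label{countable}
The map $(v,w,\nu,c)\mapsto(v+w,\nu)$ sends $\cX_1$ to $K\times\mathcal P$ and has countable fibers.
\end{lemma}
\begin{proof}
By Lemma \ref{compact}, $v+w\in K$, and the pair $(v+w,\nu)$ determines $v$, $w$, $u_\infty$ and $S$. It remains to show that only countably many values of $c$ are possible.

Let $u_j$ be an approximating sequence. By Lemma \ref{length}, the loops $f\circ\hat u_j$ have uniformly bounded lifts $F_j:\partial D\to\R^d$. Along a subsequence, on each arc of $\partial D\setminus S$, the maps $\hat u_j$ converge to a lift $\hat u_\infty$ of $u_\infty$, and the $F_j$ converge to a lift $F$ of $f\circ\hat u_\infty$. There are only countably many such lifts. By dominated convergence, $c$ is the mean of $F$ modulo $\Z^d$.
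\end{proof}

\subsection{A non-vanishing cohomology class}
Let $N:=S^{2k-1}/G$. For $0\leq j\leq2k-1$, the group $H^j(N)$ is one-dimensional. We choose generators $t_j$ as follows. If $p=2$, then $t_j=t_1^j$, where $t_1$ is the Stiefel--Whitney class of the tautological real line bundle $\ell$. If $p$ is odd, then $t_2$ is the Euler class of the complex line bundle of weight one, $t_{2j}=t_2^j$ and $t_{2j+1}=t_1t_2^j$. Let $\tau$ be the fundamental cohomology class of $T^d$. We use the same letters for the pullbacks of these classes by $v/|v|$ and by $c$.

\begin{proposition}\label{key}
For every test datum, $\tau t_r\neq0$ in $H^{d+r}(\cX/G)$.
\end{proposition}
\begin{proof}
\textbf{Step 1: solutions near the constants.} For $u\in\cB$, let $v(u)\in\C^k$ be the mean of $\pr\partial_{\bar z}u$ over $D$, and put $\mathcal F(u):=\partial_{\bar z}u-v(u)$. Then $\mathcal F$ is a smooth equivariant map into a subspace of codimension $2k$ in $W^{2,2}(D,\C^n)$, and $\cM=\mathcal F^{-1}(0)$. The Maslov index is zero, so $\mathcal F$ is Fredholm of index $n+2k$ \cite[Theorem C.1.10]{MS}. The group $G$ acts freely on $\cB^*:=\{v\neq0\}$.

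By Lemmas \ref{energy} and \ref{compact}, the set $\cM\cap\{|v|\leq\epsilon\}$ is compact when $\pi\epsilon^2<\hbar(L)$, and $\cM\cap\{v=0\}=\hat L$. At a constant map, the linearization of $\partial_{\bar z}$ is onto. Hence, for small $\delta>0$, the map $\mathcal F$ is transverse to zero on $\cM\cap\{|v|<3\delta\}$, and $v$ is a proper submersion from this manifold onto the open ball of radius $3\delta$. Radial parallel transport for a $G$-invariant connection trivializes this bundle equivariantly. In particular,
\[\mathcal S:=(\cM\cap\{|v|=\delta\})/G\cong N\times\hat L.\]

\textbf{Step 2: a class that is non-zero on $\mathcal S$.} We define $\eta\in H^{2(n-d)}(\cB^*/G)$. If $p$ is odd, put $\eta=1$. If $p=2$, take the Poincar\'e dual of the submanifold
\[(S^{2k-1}\times C\times C)/G\ \subset\ (S^{2k-1}\times\hat L\times\hat L)/G,\]
where $G$ acts antipodally on the sphere and swaps the other two factors. Let $\eta$ be its pullback by $u\mapsto(v/|v|,\hat u(1),\hat u(-1))$. In both cases $\eta$ vanishes on the open set where $\hat u(1)\notin C$ or $\hat u(-1)\notin C$. The class $\xi:=\eta\tau t_r$ has degree $n+2k-1$. We claim that
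\begin{equation}\label{pairing}
\langle\xi,[\mathcal S]\rangle\neq0.
\end{equation}

Shrink radially in the trivialization of Step 1, keeping $v/|v|$ fixed. This equivariant homotopy replaces both $\hat u(1)$ and $\hat u(-1)$ by the projection to $\hat L$, and it replaces $c$ by $f$. For odd $p$, the pairing is therefore a non-zero multiple of $\deg f$.

For $p=2$, we must restrict the Poincar\'e dual above to the diagonal $N\times\hat L$. The diagonal meets the submanifold cleanly in $N\times C$. If $E$ is the normal bundle of $C$ in $\hat L$, the excess bundle is the antidiagonal in $E\oplus E$, which descends to $\ell\otimes E$. Thus
\[\langle\xi,[\mathcal S]\rangle=\langle w_{n-d}(\ell\otimes E)\,f^*\tau\,t_1^r,[N\times C]\rangle.\]
The class $f^*\tau$ has top degree on $C$. So only the term $t_1^{n-d}$ of $w_{n-d}(\ell\otimes E)$ contributes. Since $n-d+r=2k-1$, the pairing equals $\deg(f|_C)=1\in\F_2$. This proves \eqref{pairing}.

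\textbf{Step 3: a cobordism.} Let $R$ exceed the maximum of $\rho$ on $\cM\cap\{|v|\leq2\delta\}$, and put $\cM(R):=\cM\cap\rho^{-1}(R)$. We claim that $\xi\neq0$ on $\cM(R)/G$. Otherwise $\xi$ vanishes on an open neighborhood $O$ of $\cM(R)/G$ in $\cB^*/G$.

View $\mathcal F$ as a Fredholm section of a Hilbert bundle over $\cB^*/G$. Its zero set $Z$ in the region $\mathcal A:=\{|v|\geq\delta,\ \rho\leq R+1\}/G$ is compact. Choose finitely many bounded smooth sections $\mathcal F_i$, supported in $\{|v|>\delta\}$, that span the cokernel of the linearization at every point of $Z$. This is possible because the cokernel vanishes where $|v|\leq2\delta$. Fredholm maps are locally proper. So there is a closed neighborhood $U$ of $Z$ in $\mathcal A$ in which the zero sets of $\mathcal F+\sum\epsilon_i\mathcal F_i$ are compact for small $\epsilon$, and lie in any given neighborhood of $Z$ once $\epsilon$ is small enough. By Sard's theorem they are cut out transversally for generic small $\epsilon$.

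Cut such a zero set at a regular value of $\rho$ close to $R$. We obtain a compact manifold $W\subset\cB^*/G$ with
\[\partial W=\mathcal S\sqcup\mathcal S',\qquad\mathcal S'\subset O.\]
If $p$ is odd, then $W$ is orientable. Indeed, the spin structure on $\hat L$ orients the determinant line bundle over $\cB$ \cite[Section 8.1]{FOOO}. The group $G$ preserves this orientation, because it has odd order and $\cB$ is connected. For every $p$ we conclude that $\langle\xi,[\mathcal S]\rangle=\pm\langle\xi,[\mathcal S']\rangle=0$, which contradicts \eqref{pairing}.

\textbf{Step 4: passing to the limit.} By Step 3 and (P), the class $\tau t_r$ is non-zero on $(\cM(R)\cap\cM^C)/G$ for all large $R$. Suppose that it vanished on $\cX/G$. It would then vanish on the quotient of an invariant neighborhood of $\cX$ in $(\C^k\setminus\{0\})\times\C^n\times\mathcal P\times T^d$. By the definition of $\cX$, this neighborhood contains $\Theta(\cM(R)\cap\cM^C)$ for large $R$. This is a contradiction.
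\end{proof}

\section{Proof of Theorem \ref{main}}\label{pfmain}
\subsection{Producing two bubbles}
\begin{lemma}\label{two}
Let $L\subset\bar B^{2k}(1)\times\C^{n-k}$ satisfy $\hbar(L)\geq1/2$, and suppose that it has a test datum with $p=2$ and $r\geq2$. Then $\hbar(L)=1/2$ and $\dim\cX_1\geq d+r-1$.
\end{lemma}
\begin{proof}
At each point of $\cX$, the measure $\nu$ has one or two atoms. If it has two, then both have mass $1/2$ and the point lies in $\cX_1$. Consider
\[\tilde{\cX}:=\{((v,w,\nu,c),\zeta)\in\cX\times\partial D:\nu(\{\zeta\})\geq1/2\}.\]
This set is compact, because $\nu(\{\zeta\})$ is upper semicontinuous in $(\nu,\zeta)$. The projection $\varpi:\tilde{\cX}/G\to\cX/G$ is onto, and its fibers have one or two points.

The coordinate $\zeta$ is an equivariant map from $\tilde{\cX}$ to the circle with the antipodal action. So $\varpi^*t_1$, the class of the double cover $\tilde{\cX}\to\tilde{\cX}/G$, is pulled back from $\RP^1$. Its square is zero, and since $r\geq2$ we get $\varpi^*(\tau t_r)=0$.

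Define a sheaf $\mathcal Q$ on $\cX/G$ by the exact sequence
\[0\to\F_2\to\varpi_*\F_2\to\mathcal Q\to0.\]
Its stalks vanish except at points with two atoms. As $\varpi$ is proper with finite fibers, the cohomology of $\varpi_*\F_2$ is that of $\tilde{\cX}/G$. We obtain an exact sequence
\[H^{d+r-1}(\cX_1/G;\mathcal Q)\longrightarrow H^{d+r}(\cX/G)\xrightarrow{\ \varpi^*\ }H^{d+r}(\tilde{\cX}/G).\]
By Proposition \ref{key}, $\varpi^*$ has a non-trivial kernel, so the first group is non-zero. Hence $\dim\cX_1\geq d+r-1$ by (D1) and (D3). Moreover $\mathcal Q\neq0$, so some measure has two atoms, and $\hbar(L)=1/2$.
\end{proof}

By Gromov's theorem \cite{Gr}, no Lagrangian in $\C^n$ is exact. So there is always a map $f:L\to\R/\Z$ that is onto on fundamental groups. For $n\geq3$, a generic loop $C\subset L$ on which $f$ has degree one is embedded. With $p=2$ and $\hat L=L$, this is a test datum with $d=1$ and $r=2k-n$, provided that $2k\geq n$.

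\begin{corollary}\label{cylinder}
If $n\geq3$ and $2k\geq n+2$, then every Lagrangian $L\subset\bar B^{2k}(1)\times\C^{n-k}$ has $\hbar(L)\leq1/2$.\qed
\end{corollary}

\subsection{Estimating the dimension of $K$}
\begin{proposition}\label{inequality}
Let $L\subset\bar B^{2n}(1)$ satisfy $\hbar(L)\geq1/2$. For every test datum with $p=2$ we have
\begin{equation}\label{dimineq}
n+2d-2\leq\max\{\dim K,\ \dim(K\cap q(C))+2\}.
\end{equation}
\end{proposition}
\begin{proof}
Here $k=n$ and $r=n+d-1\geq2$. So $\dim\cX_1\geq n+2d-2$ by Lemma \ref{two}.

At a point of $\cX_1$ we have $w=0$, $u_\infty=v\bar z$ and $v\in K$. The measure $\nu$ lies in the M\"obius band
\[\mathcal P_2:=\{\tfrac12(\delta_{\zeta_1}+\delta_{\zeta_2}):\zeta_1,\zeta_2\in\partial D\}.\]
The approximating maps lie in $\cM^C$. Therefore, if $1$ is not an atom, then $v=u_\infty(1)\in q(C)$. If $-1$ is not an atom, then $-v=u_\infty(-1)\in q(C)$. If both are atoms, then $\nu=\frac12(\delta_1+\delta_{-1})$.

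Put $K_C:=K\cap q(C)$. Since $K=-K$, the pair $(v,\nu)$ lies in
\[\big(K\times\{\tfrac12(\delta_1+\delta_{-1})\}\big)\ \cup\ \big((K_C\cup-K_C)\times\mathcal P_2\big).\]
By Lemma \ref{countable}, (D2) and (D3), the dimension of $\cX_1$ is at most the right side of \eqref{dimineq}.
\end{proof}

\subsection{Concluding the proof}
Suppose that $\hbar(L)\geq1/2$ and that $L$ is not contained in the boundary. Then $K\neq L$. By Lemma \ref{continuation}, $K$ is nowhere dense in $L$, and so $\dim K\leq n-1$ by (D4).

Assume first that $n\geq3$. Use the test datum with $d=1$ described before Corollary \ref{cylinder}. Parametrize $C$ by $\R/\Z$. For each rational parameter, the condition that its image avoids $K$ is open and dense in the space of embedded loops. By Baire's theorem we may impose all these conditions at once. Then $K\cap C$ is nowhere dense in $C$, so it has dimension at most $0$. Now \eqref{dimineq} gives
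\[n\leq\max\{n-1,2\},\]
which is false.

Now let $n=2$. Let $\hat L$ be $L$ if $L$ is orientable, and its orientation cover otherwise. Since $H^1(L;\R)\neq0$, the surface $\hat L$ has positive genus, so it has a map $f$ of degree one to $T^2$. With $p=2$ and $C=\hat L$, inequality \eqref{dimineq} gives $4\leq\dim K+2\leq3$. This is again false.\qed

\section{Proof of Theorem \ref{classification}}\label{pfclass}
\subsection{Reduction to projective space}
A Lagrangian $L\subset\partial\bar B^{2n}(1)$ is tangent to the Hopf fibers. Hence $L=P^{-1}(\bar L)$ for a Lagrangian $\bar L\subset\CP^{n-1}$, and every Lagrangian $\bar L$ arises in this way. The sphere is $2$-connected, so
\[\pi_2(\C^n,L)\cong\pi_1(L)\cong\pi_2(\partial\bar B^{2n}(1),L)\cong\pi_2(\CP^{n-1},\bar L).\]
These isomorphisms preserve the area $\omega$. They also preserve the Maslov index $\mu$, because along the sphere $T\C^n\cong P^*T\CP^{n-1}\oplus\C$ and $TL\cong P^*T\bar L\oplus i\R$. A Hopf circle on $L$ has $\omega=1$ and $\mu=2n$.

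If $\bar L$ is monotone of minimal Maslov number $n$, it follows that $\mu=2n\,\omega$ and $\Amin(L)=1/2$. So $L$ is globally extremal.

Conversely, let $L$ be globally extremal. By Corollary \ref{boundary}, $L=P^{-1}(\bar L)$, and the periods of $\lambda|_L$ form the group $\frac12\Z$. Thus $2\lambda|_L=dg$ for a map $g:L\to\R/\Z$ that is onto on fundamental groups and satisfies $g\circ\sigma_s=g+2s$. It is a fiber bundle with connected fiber $\Lambda:=g^{-1}(0)$ and monodromy $x\mapsto-x$. The maps
\[P:\Lambda\to\bar L\qquad\text{and}\qquad q:\Lambda\times\R/\Z\to L,\quad q(x,s)=\sigma_s(x),\]
are double coverings.

\subsection{Monotonicity}
\begin{lemma}\label{betti}
If $n\geq3$, then $H^1(\bar L;\R)=0$.
\end{lemma}
\begin{proof}
Otherwise $H^1(\Lambda;\R)\neq0$, so there is a map $f_1:\Lambda\to\R/\Z$ that is onto on fundamental groups. Since $\dim\Lambda\geq2$, embedded circles generate $H_1(\Lambda;\Z)$. Choose one, $C_1$, on which $f_1$ has odd degree. Then
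\[p=2,\qquad\hat L=\Lambda\times\R/\Z,\qquad C=C_1\times\R/\Z,\qquad f=f_1\times\mathrm{id}\]
is a test datum with $d=2$. We have $\dim q(C)\leq2$, because $q|_C$ is an immersion. So \eqref{dimineq} gives $n+2\leq\max\{n,4\}$, which is false for $n\geq3$.
\end{proof}

For $n\geq3$, the lemma shows that a Hopf circle spans $H_1(L;\R)$. Hence $\mu=2n\,\omega$. As the areas form the group $\frac12\Z$, both $L$ and $\bar L$ are monotone of minimal Maslov number $n$. For $n=2$, the circle $\bar L$ cuts $\CP^1$ into two disks with areas in $\frac12\Z$. Both therefore have area $1/2$, and the same conclusion holds.

\subsection{The homotopy type}
\begin{theorem}[Konstantinov--Smith \cite{KS}]
A closed connected monotone Lagrangian in $\CP^m$ of minimal Maslov number $m+1$ is homeomorphic to the quotient of $S^m$ by a free involution.
\end{theorem}
The connected double cover $\Lambda$ of $\bar L$ is therefore homeomorphic to $S^{n-1}$. The monodromy of $g$ has no fixed points, so it is homotopic to the antipodal map. Hence $L$ is homotopy equivalent to the mapping torus of the antipodal map, which is $L_0$.\qed

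\section{Proof of Theorem \ref{tori}}\label{pftori}
Suppose that $\hbar(L)\geq1/k$. We show that $K=L$. Let $\hat L$ be the given cover and $f:\hat L\to T^n$ a smooth map of non-zero degree. Choose an odd prime $p>k$ that does not divide $\deg f$, and put $C=\hat L$. This is a test datum with $d=n$ and $r=2k-1$. By Proposition \ref{key}, $\tau t_1t_2^{k-1}\neq0$ on $\cX/G$.

The moments $m_j(\nu):=\int z^jd\nu$ are equivariant of weight $j$. So $(m_1,\dots,m_{k-1})$ is a section of a complex vector bundle over $\cX/G$ with Euler class $\pm(k-1)!\,t_2^{k-1}$. Put
\[\cX_0:=\{m_1=\dots=m_{k-1}=0\}\subset\cX.\]
Since $p>k$, the class $t_2^{k-1}$ vanishes on the complement of $\cX_0/G$. By (P), $\tau t_1\neq0$ on $\cX_0/G$. Hence
\begin{equation}\label{dimX0}
\dim\cX_0\geq n+1.
\end{equation}

\begin{lemma}
At every point of $\cX_0$, the measure $\nu$ is the uniform probability measure on the vertices of a regular $k$-gon inscribed in $\partial D$.
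\end{lemma}
\begin{proof}
Let $\zeta$ be any atom of $\nu$. Consider the harmonic extension of the Fej\'er kernel,
\[\Phi(z):=1+2\operatorname{Re}\sum_{j=1}^{k-1}\Big(1-\frac jk\Big)(z\bar\zeta)^j.\]
On $\partial D$ it equals $\frac1k|\sum_{j=0}^{k-1}(z\bar\zeta)^j|^2$. Thus $\Phi\geq0$ on $D$, $\Phi(\zeta)=k$, and $\Phi$ vanishes only at the points $z\neq\zeta$ with $z^k=\zeta^k$. Since the moments vanish,
\[1\geq\nu(D)=\int\Phi\,d\nu\geq k\,\nu(\{\zeta\})\geq k\,\hbar(L)\geq1.\]
So equality holds throughout. Therefore $\nu$ has mass $1$, it is concentrated on $\{z^k=\zeta^k\}$, and each of its atoms has mass $1/k$.
\end{proof}

These measures form a circle in $\mathcal P$, and $\cX_0\subset\cX_1$. By Lemma \ref{countable}, (D2) and (D3), we get $\dim\cX_0\leq\dim K+1$. With \eqref{dimX0} this gives $\dim K=n$. By (D4) and Lemma \ref{continuation}, $K=L$.\qed

\section{Proof of Theorem \ref{surface}}\label{pfsurface}
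\subsection{The upper bound}
\begin{theorem}[Cieliebak--Mohnke {\cite[Remark 1.19]{CM}}]\label{sixth}
Scale $\CP^2$ so that lines have area $R$. Every Lagrangian surface in $\CP^2$ that carries a metric of negative curvature has $\Amin\leq R/6$.
\end{theorem}

We recall the count behind this estimate. One stretches the neck for lines through a point of the surface with a prescribed tangent. All closed geodesics are non-contractible and have Morse index zero. By \cite[Proposition 3.1]{CM}, a simple sphere with $l$ punctures in the cotangent bundle generically has $l\geq4$ if it passes through the point, and $l\geq6$ if it also has the prescribed tangent. A cover of degree $e\geq2$ that is branched at the marked point has at least $e(l-2)+3\geq7$ punctures, by the Riemann--Hurwitz formula. So the constrained component has at least six punctures. The rest of the building caps each of them by a disk of positive area.

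Now suppose that $L\subset\bar B^4(1)$ has $\chi(L)<0$ and $a:=\Amin(L)>1/5$. Then $L$ lies in the open ball of capacity $5a$, which compactifies to $\CP^2$ with lines of area $5a$. All disks in $\CP^2$ with boundary on $L$ have areas in $a\Z$. This contradicts Theorem \ref{sixth}, since $a>5a/6$. Hence $\Amin(L)\leq1/5$.

It remains to construct a surface as in the theorem in $\bar B^4(5)$ with integer periods of $\lambda$. We use the tropical construction of Mikhalkin \cite{Mi} and Matessi \cite{Ma}. The first non-orientable Lagrangian surfaces in $\C^2$ are due to Givental \cite{Gi}.

\subsection{A Lagrangian pair of pants}
Let $(\xi,\phi)\in\R^2\times\R^2/\Z^2$ be coordinates on $T^*T^2$, with Liouville form $\xi\cdot d\phi$.

\begin{lemma}[cf.\ \cite{Mi,Ma}]\label{pants}
For every $\epsilon>0$ there is a properly embedded exact Lagrangian pair of pants $\Pi\subset T^*T^2$ which, over $\{|\xi|\geq\epsilon\}$, is the union of the half-cylinders
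\[\{\xi=(s,0),\ \phi_1=\tfrac12\},\qquad\{\xi=(0,s),\ \phi_2=\tfrac12\},\qquad\{\xi=(-s,-s),\ \phi_1+\phi_2=\tfrac12\},\]
where $s>0$.
\end{lemma}
\begin{proof}
Identify $(\C^*)^2$ with $T^*T^2$ by
\[\xi_j=-\log|w_j|,\qquad\phi_1=\frac{\arg w_2}{2\pi},\qquad\phi_2=-\frac{\arg w_1}{2\pi}.\]
Then $d\xi\wedge d\phi$ is a multiple of $\operatorname{Im}(d\log w_1\wedge d\log w_2)$. So the complex line $1+w_1+w_2=0$ is Lagrangian.

Each of its three ends is, in linear symplectic coordinates, the graph of a closed $1$-form over one of the half-cylinders. For the first end the form is $\xi_2d\phi_2-(\phi_1-\frac12)d\xi_1$. These forms decay exponentially with all derivatives. They therefore have zero period and exponentially decaying primitives. Cutting off the primitives far out makes the ends cylindrical. The Liouville form vanishes on the three cylinders, whose circles generate the first homology, so the resulting Lagrangian is exact. Finally, rescale $\xi$.
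\end{proof}

\subsection{Concluding the proof}
Let $X_j=\pi|z_j|^2$ and $\theta_j=\arg(z_j)/2\pi$, so that $\lambda=X\cdot d\theta$ on $(\C^*)^2$. The equations
\[X=(2,2)+\xi_1(3,-2)+\xi_2(-2,3),\qquad\phi_1=3\theta_1-2\theta_2,\qquad\phi_2=-2\theta_1+3\theta_2\]
define a five-fold covering $(X,\theta)\mapsto(\xi,\phi)$ from $\R^2\times T^2$ to $T^*T^2$. It satisfies
\begin{equation}\label{liouville}
X\cdot d\theta=\xi\cdot d\phi+2(d\theta_1+d\theta_2).
\end{equation}
Take $\epsilon$ small, and let $\tilde\Pi$ be the preimage of $\Pi$. It is an embedded Lagrangian with $\chi(\tilde\Pi)=-5$. It is connected, because $\pi_1(\Pi)\to\pi_1(T^2)$ is onto. It has three ends, which lie over the rays from $(2,2)$ in the primitive directions $(3,-2)$, $(-2,3)$ and $(-1,-1)$. These rays leave the positive quadrant at $(5,0)$, $(0,5)$ and $(0,0)$.

Let $\Sigma$ be the closure in $\C^2$ of the part of $\tilde\Pi$ over the open quadrant. The first end is given by $2X_1+3X_2=10$ and $3\theta_1-2\theta_2=\frac12$. Its closure is parametrized by
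\[(t,y)\mapsto\Big(\sqrt{\tfrac5\pi-\tfrac32y^2}\;e^{4\pi it},\ -iy\,e^{6\pi it}\Big),\qquad(t,y)\sim(t+\tfrac12,-y).\]
This is a smoothly embedded M\"obius band whose core is the Hopf circle $\{X_1=5,\ z_2=0\}$. The second end is obtained from the first by swapping the coordinates. The third end closes up to a disk in the plane $\{z_2=-\bar z_1\}$. Thus $\Sigma$ is a closed embedded non-orientable Lagrangian surface with $\chi(\Sigma)=-5+1=-4$.

The function $X_1+X_2$ is close to $4$ over the small disk $\{|\xi|\leq\epsilon\}$. It increases from $4$ to $5$ along the first two rays and decreases along the third. So $\Sigma\subset\bar B^4(5)$, and $\Sigma$ meets the boundary exactly in the two core circles.

The group $H_1(\Sigma;\Z)$ is generated by loops in $\tilde\Pi$ and by the two cores. By \eqref{liouville} and the exactness of $\Pi$, the former have even integer $\lambda$-periods. The cores have period $5$. Hence $\Amin(\Sigma)\geq1$. After rescaling to $\bar B^4(1)$, we get $\Amin(\Sigma)\geq1/5$, and the upper bound gives equality.\qed

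\medskip
This construction is four-dimensional, and we leave the following open.

\begin{question}
For $n\geq3$, is there a closed $n$-manifold $Q$ with a Lagrangian embedding into $\bar B^{2n}(1)$ that maximizes $\Amin$ among the Lagrangian embeddings of $Q$ and meets the interior of the ball?
\end{question}

\end{document}
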